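\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\RR}{\mathbb{R}}
\newcommand{\V}{\mathcal V}
\newcommand{\X}{\mathcal X}
\newcommand{\NN}{\mathcal N}
\newcommand{\HH}{\mathcal H}
\newcommand{\CC}{\mathcal C}
\newcommand{\e}{\varepsilon}
\newcommand{\one}{\mathbf 1}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\Per}{Per}
\DeclareMathOperator*{\essinf}{ess\,inf}
\DeclareMathOperator*{\esssup}{ess\,sup}

\title[Convergence to the minimal traveling wave]{Convergence to the minimal traveling wave for Fisher-type equations with a flux in divergence form, in any dimension}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
The slowest traveling wave of a reaction-diffusion equation is expected to describe how localized data propagate.

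We consider Fisher-type equations in $\RR^N$ with an isotropic monotone flux of bounded diffusivity, which may degenerate or saturate. We prove that every invading solution with compactly supported datum converges to the minimal wave, possibly discontinuous, placed at $|x|=m(t)+\zeta(x/|x|)$. The function $m$ is the same for all data and $\zeta$ is Lipschitz. The proof uses neither a linearization nor a strong maximum principle.

For smooth regular fluxes we compute $m(t)$ up to $o(1)$, with an additional hypothesis when the wave is pushed and not classic.

We also show that the gap between the singular and the classic minimal speeds has a dynamical meaning. When they differ, every invading solution has jumps all along its front at arbitrarily large times. When the minimal wave is classic, every invading solution becomes smooth.
\end{abstract}

\maketitle

\section{Introduction}

Since the works of Fisher \cite{F} and of Kolmogorov, Petrovsky and Piskunov \cite{KPP}, propagation in the equation $u_t=\Delta u+u(1-u)$ has been described by means of its slowest traveling wave, $U(x-2t)$. Aronson and Weinberger \cite{AW} showed that compactly supported data spread in $\RR^N$ at speed $2$, and Bramson \cite{B} and G\"artner \cite{Ga} found a logarithmic delay. The complete description is due to Roquejoffre, Rossi and Roussier-Michon \cite{RRR}:
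\begin{equation}\label{goal}
u(t,x)-U\big(|x|-m(t)-\zeta(x/|x|)\big)\to0,\qquad t\to\infty,
\end{equation}
where $m(t)=2t-\frac{N+2}{2}\log t$ and $\zeta$ is a Lipschitz function that depends on the datum.

The purpose of this paper is to prove \eqref{goal} for
\begin{equation}\label{rd}
u_t=\dv A(u,\nabla u)+f(u),\qquad A(u,p)=a(u,|p|)\frac{p}{|p|},\qquad x\in\RR^N,\ N\ge1.
\end{equation}
We always assume\footnote{A dot denotes the derivative with respect to $u$. Relations between measurable functions or sets are understood up to null sets.}
\begin{itemize}
\item[$(H_f)$] $f\in C^1[0,1]$, $f(0)=f(1)=0$, $f>0$ in $(0,1)$ and $\dot f(1)<0$.
\item[$(H_a)$] $a:[0,1]\times[0,\infty)\to\RR$ is locally Lipschitz, $a\not\equiv0$, $a(u,0)=0$ and, for some $M$, $\ 0\le\partial_sa\le M$ and $|\partial_ua|\le M(1+s)$.
\end{itemize}
The flux may be bounded in $s$, and it may vanish on whole intervals of levels. Some examples are
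$$
s,\qquad u^ns,\qquad \frac{u^ns}{\sqrt{u^2+s^2}},\qquad \frac{D(u)\,s}{\sqrt{1+s^2}},
$$
with $n\ge1$ and $D\ge0$ Lipschitz and nontrivial. The third one gives the relativistic heat equation when $n=1$, and the flux-saturated porous media equation of \cite{CCCSS} when $n>1$. No KPP condition is imposed on $f$.

The traveling waves of \eqref{rd} were analyzed by Arias and Campos \cite{AC}. Put $a_+(u)=\lim_{s\to\infty}a(u,s)$. Their main hypotheses, which we need only in Sections \ref{LOG} and \ref{JUMP}, are
\begin{itemize}
\item[$(H_r)$] The flux is {\bf regular}: $a\in C^1$ and $\partial_sa>0$.
\item[$(H_c)$] $a_+:[0,1]\to[0,\infty]$ is continuous.
\end{itemize}
They found two thresholds $\sigma_s\le\sigma_r$. Classic waves exist above $\sigma_r$, while between $\sigma_s$ and $\sigma_r$ the profiles have jumps. They also exhibited discontinuous waves slower than $\sigma_s$ that satisfy the Rankine--Hugoniot condition. Which of these waves is seen in the Cauchy problem was left open.

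Results on the Cauchy problem have been obtained for particular fluxes. For the relativistic heat equation on the line, Calvo, Campos and Oliver-Bonafoux \cite{CCO} recently proved that solutions spread at the minimal speed. Their proof uses the preservation of log-concavity, which excludes the equation of \cite{CCCSS}, and they ask whether there is convergence to the wave. For porous media and doubly nonlinear diffusion, convergence of radial solutions is proved in \cite{DQZ,DGQ}. Nonradial fronts are located there up to $O(1)$, and \eqref{goal} is stated in \cite{DGQ} as the expected result.

We work with the solution selected by vanishing viscosity, the same approximation that singles out $\sigma_s$ in \cite{AC}. It is introduced in Section \ref{VS}. In Section \ref{FO} we define $\sigma_s$ and the minimal profile $U$ under $(H_a)$, and we show that $\sigma_s$ is the speed of propagation.

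Sections \ref{RAD} and \ref{CONV} contain the main result, Theorem \ref{main}: \emph{there is a function $m(t)$, determined by $N$, $a$ and $f$, such that \eqref{goal} holds for every invading solution with compactly supported datum.} The convergence is uniform when $U$ is continuous, and in general it is the uniform convergence of each level set. For vanishing viscosity solutions this answers the question in \cite{CCO}, in every dimension. It also confirms the expectation of \cite{DGQ} for the porous media fluxes $u^ns$, $n\ge1$, and reactions satisfying $(H_f)$.

In Section \ref{LOG} we take $a$ regular and $a,f$ smooth, and we obtain
$$
m(t)=\sigma_st-\Gamma\log t+\text{const}+o(1),\qquad \sigma_s\Gamma\in\{(N+2)d,\ Nd,\ (N-1)d_*\},
$$
see Theorem \ref{log}. Here $d=\partial_sa(0,0)$, and $d_*$ is an explicit average of the diffusivity along the wave. For linear diffusion these three regimes appear in \cite{B,Ga,U,Gi,AHR}.

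In Section \ref{JUMP} we prove that when $\sigma_s<\sigma_r$ no invading solution remains continuous, and that when the minimal wave is classic all of them become smooth. Appendix \ref{APP} contains the construction of the solution.

\medskip
\noindent{\bf Some remarks on the method.}
The proof of \eqref{goal} in \cite{RRR} computes $m(t)$ from the linearization at $u=0$. Under $(H_a)$ there is no such linearization, and we compare solutions with each other instead. Let $w_\ell$ start from the indicator of a ball of radius $\ell$. It crosses any radially decreasing solution $v$ at most once. We show that, as a consequence,
$$
\max_\ell\Big\{\ell-\frac1b\int(w_\ell(t)-v(t))_+\,dx\Big\}
$$
is nondecreasing in time, for suitable $b>0$. This monotonicity replaces the usual stability estimates, and it forces $v$ to follow one member of the family $w_\ell$. A nonradial solution is then trapped, in each direction, between two radial solutions with distant centers.

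Several tools are classical: the comparison of steepness \cite{KPP,Ma}, the reflection argument of Jones \cite{J}, and the doubling of variables \cite{Ku,Ca}. Radial solutions with shifted radius are also used to find a directional phase in \cite{St}, for a Stefan problem. The barriers in Section \ref{LOG} combine the corrections of \cite{FM,Ro}, the curvature-dependent waves of \cite{DQZ,DGQ}, and a matching with a Gaussian tail as in \cite{AS}. The theory of entropy solutions \cite{ACM} is not used, and we do not discuss its equivalence with vanishing viscosity.

\section{Viscosity approximations}\label{VS}

Throughout the paper $L=\max|\dot f|$, and $k_0\in(1/2,1)$ and $\mu>0$ are fixed so that $\dot f\le-\mu$ in $[k_0,1]$. For $0<\e\le1$ let $a^\e=a+\e s$ and
$$
\NN^\e[u]=u_t-\dv A(u,\nabla u)-\e\Delta u-f(u).
$$
We enlarge $M$ so that $(H_a)$ holds for all the $a^\e$. Initial data are taken in
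$$
\X=\{u_0:\ 0\le u_0\le1,\ e^{|x|}u_0\in L^2(\RR^N)\},
$$
and $u^\e$ denotes the solution of $\NN^\e[u^\e]=0$ with datum $u_0$. It is continuous for $t>0$. The following result is proved in Appendix \ref{APP}, together with the comparison principle for $\NN^\e$.

\begin{proposition}\label{cauchy}
As $\e\to0$, $u^\e$ converges in $C([0,T];L^1)$, for every $T$, to a function $u(t)=S_tu_0$. The maps $S_t$ form a semigroup on $\X$ that commutes with isometries, and any two trajectories satisfy
\begin{equation}\label{kato}
\Big[\int(u-v)_+\,dx\Big]_{t_1}^{t_2}\le\int_{t_1}^{t_2}\!\!\int_{\{u>v\}}\big(f(u)-f(v)\big)\,dx\,dt,\qquad t_1<t_2.
\end{equation}
In particular, $S_t$ preserves order and is Lipschitz in $L^1$.
\end{proposition}

We call $S_tu_0$ the {\bf solution} of \eqref{rd}. It is {\bf invading} if $u(t)\to1$ in $L^\infty_{loc}$. From now on {\bf radial} means radially symmetric and nonincreasing in $|x|$.

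Comparing $u^\e$ with its reflection in a half-space, we see that radial data give radial solutions. In the same way, if $u_0$ is supported in $B_{\rho_0}$, then
\begin{equation}\label{refl}
u^\e(t,x')\le u^\e(t,x)\quad\text{whenever }|x-y|\le|x'-y|\text{ for all }y\in B_{\rho_0},
\end{equation}
and $u$ inherits this property. For $|x|\ge2\rho_0$, \eqref{refl} bounds $u^\e(t,x)$ from above and from below by the values of $u^\e(t)$ in two truncated cones of fixed size with vertex $x$. Hence the convergence in $L^1$ gives, for fixed $\eta,T>0$ and small $\e$,
\begin{equation}\label{unif}
\essinf_{B_\eta(x)}u(t)-\eta\le u^\e(t,x)\le\esssup_{B_\eta(x)}u(t)+\eta,\qquad 0<t\le T,\ |x|\ge2\rho_0.
\end{equation}
For radial data the same holds in $|x|\ge1$.

For a radial $v\in\X$ and $k\in(0,1)$, let $R_v(k)\ge0$ be the radius of the ball $\{v>k\}$. It is nonincreasing and right continuous in $k$. For solutions we write $R_v(t,k)$. If $\omega=|B_1|$ and $g\in C^1[0,1]$, then
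\begin{equation}\label{layer}
\int_{\{z>v\}}\big(g(z)-g(v)\big)\,dx=\omega\int_0^1\dot g(k)\,(R_z^N-R_v^N)_+\,dk.
\end{equation}
We write $z\succ v$ if there is $\bar k\in[0,1]$ such that $R_z\le R_v$ in $(0,\bar k)$ and $R_z\ge R_v$ in $(\bar k,1)$. Equivalently, there is $\bar r\in[0,\infty]$ such that $z\ge v$ for $|x|<\bar r$ and $z\le v$ for $|x|>\bar r$. Note that $\one_{B_\ell}\succ v$ for every $\ell$ and every radial $v$.

\begin{lemma}\label{cross}
If $z,v\in\X$ are radial and $z\succ v$, then $S_tz\succ S_tv$ for all $t>0$.
\end{lemma}

\begin{proof}
The existence of $\bar r$ is preserved by limits in $L^1$. So it suffices to treat the viscous equation, with continuous radially symmetric data having this sign pattern. Suppose that $z^\e<v^\e$ at $(T,r_1)$ and $z^\e>v^\e$ at $(T,r_2)$, with $r_1<r_2$. By comparison, every component of $\{z^\e\ne v^\e\}$ in $[0,T]\times[0,\infty)$ meets $t=0$. Thus two disjoint paths in this strip join $(T,r_1)$ to a point $(0,r_1')$ with $r_1'\ge\bar r$, and $(T,r_2)$ to a point $(0,r_2')$ with $r_2'\le\bar r$. This is impossible in the plane.
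\end{proof}

\section{The first order equation and the speed of propagation}\label{FO}

For $V>0$ let $H^\e(u,V)=1/s$, where $s$ solves $a^\e(u,s)=V$. This function is locally Lipschitz, decreasing in $V$ and increasing in $\e$, and $\e\le VH^\e\le M$. As in \cite{AC}, a decreasing wave of speed $c\ge0$ is described by its flux $V(u)$ at the level $u$, which solves
\begin{equation}\label{ode}
\dot V=c-f(u)H^\e(u,V).
\end{equation}
Solutions satisfy $-2Mf\le\frac{d}{du}V^2\le2cV-2\e f$. Two of them, with speeds $c_1$ and $c_2$, satisfy
\begin{equation}\label{contr}
(V_1-V_2)_+(u)\le(V_1-V_2)_+(u')+(c_2-c_1)_+(u'-u),\qquad u<u'.
\end{equation}
Therefore, given $\beta\in(1/2,1]$ and $\eta\ge0$, there is a unique solution $V^\e_{c,\beta,\eta}\in C[0,\beta]$ that is positive in $(0,\beta)$ and equals $\eta$ at $\beta$. The case $\eta=0$ is obtained as a monotone limit. These functions are equicontinuous and decrease as $\e\downarrow0$, so they converge uniformly. We put
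$$
V^\e_c=V^\e_{c,1,0},\qquad \V_c=\lim_{\e\to0}V_c^\e,\qquad \sigma_s=\min\{c\ge0:\ \V_c(0)=0\},
$$
and we note that $V_c^\e\le\sqrt{ML}\,(1-u)$.

The minimum exists and is positive. Indeed, $\V_c(0)$ is continuous and nonincreasing in $c$, by \eqref{contr}. It vanishes for $c>2\sqrt{ML}$, since then $V^\e_c$ stays below the line $\sqrt{ML}\,u$. If $\V_0(0)$ were zero, then $V_0^\e\to0$ uniformly and $\int_0^1fH^\e\,du\to0$. But on an interval where $a(u,s_0)$ is bounded away from zero for some $s_0$, we would have $H^\e\ge1/s_0$ for small $\e$.

The wave associated with $V=V^\e_{c,\beta,\eta}$ takes the value $k$ at the position
\begin{equation}\label{Y}
Y^\e(k)=\int_k^{1/2}H^\e(u,V)\,du=\int_k^{1/2}\Big(\frac cf-\frac{V\dot f}{f^2}\Big)du-\Big[\frac Vf\Big]_k^{1/2}.
\end{equation}
Hence $Y^\e$ converges to a continuous nonincreasing function $Y$, uniformly on compact subsets of $(0,\beta]\cap(0,1)$. Since $H^\e\le M/V$, the convergence extends to $k=0$ or $k=1$ if the limit of $V$ is positive there.

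From now on $\sigma=\sigma_s$ and $\V=\V_\sigma$. The {\bf minimal profile} $U$ is defined by
$$
X(k)=\int_k^{1/2}\frac{\sigma\,du-d\V(u)}{f(u)},\qquad U(z)=\sup\{k:\ X(k)>z\},
$$
with $\sup\emptyset=0$. The jumps of $U$ are the intervals where $X$ is constant. Under $(H_r)$ and $(H_c)$ these are the speed and, up to reflection, the profile of \cite{AC}, see Sections 4 and 6 there. By \eqref{contr} and \eqref{Y}, on each fixed compact interval of levels,
\begin{equation}\label{YX}
|Y-X|\le C\big(|c-\sigma|+1-\beta+\eta\big).
\end{equation}

Let $W$ be the radial function with $\{W(t)>k\}=B_{\xi(t)+Y^\e(k)}$ for $0<k<\beta$, and $W\le\beta$. Where $0<W<\beta$,
\begin{equation}\label{res}
\NN^\e[W]=|\nabla W|\Big(\xi'-\dot V-fH^\e+\frac{N-1}{|x|}VH^\e\Big).
\end{equation}
Taking into account the sign of the jumps of the flux, we obtain two kinds of barriers.
\begin{itemize}
\item[$(B1)$] If $\beta<1$, $\eta=0$ and $\xi'\le c-M(N-1)/|x|$ where $0<W<\beta$, then $W$ is a subsolution in $\{W>0\}$. It is a subsolution in the whole space if $V(0)>0$.
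\item[$(B2)$] If $\beta=1$, $\eta>0$ and $\xi'\ge c$, then $W$ is a supersolution in $\{W>0\}$.
\end{itemize}

\begin{theorem}\label{speed}
\begin{enumerate}
\item If $u_0$ is supported in $B_\rho$ and $\gamma>0$, then $\{u(t)>k\}$ is contained in the ball of radius $\rho+(\sigma+\gamma)t+\frac M\gamma|\log k|$.
\item Given $c\in(0,\sigma)$ and $\beta<1$ close enough to $1$, there is $\rho_1$ with the following property. If $r\ge0$ and $u_0\ge\beta$ in $B_{r+\rho_1}$, then $u^\e(t)\ge\beta$ in $B_{r+ct}$ for all $t$ and all small $\e$.
\end{enumerate}
Thus all the levels of an invading solution with compactly supported datum spread at speed $\sigma_s$.
\end{theorem}

\begin{proof}
(1) If $a(u,s)+\e s=V+\gamma u$, then either $a(u,s)\ge V$ or $\e s\ge\gamma u$. So $H^\e(u,V+\gamma u)\le H^{\e'}(u,V)+\e/(\gamma u)$ for every $\e'$. Taking $V=V_\sigma^{\e'}$ and letting $\e'\to0$, we find that $\tilde V=\V+\gamma u$ satisfies, in distributions,
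$$
\dot{\tilde V}+fH^\e(u,\tilde V)\le c:=\sigma+\gamma+L\e/\gamma.
$$
By \eqref{res}, the function with radii $\rho+ct+\int_k^1H^\e(u,\tilde V)\,du$ is a weak supersolution. The integral is at most $\frac M\gamma|\log k|$, and we let $\e\to0$.

(2) Fix $c'\in(c,\sigma)$ and take $\beta$ with $\V_{c'}(\beta)<\V_{c'}(0)$. By \eqref{contr}, $V^\e_{c',\beta,0}(0)$ is bounded away from zero for small $\e$, so $Y^\e$ is uniformly bounded in $[0,\beta]$. We apply $(B1)$ with $\xi'=c$ and $\xi(0)-r$ a large constant.
\end{proof}

The next lemma shows, in particular, that data close to $1$ on a large ball are invading.

\begin{lemma}\label{expo}
There are $\beta_1<1$, $\rho_1$ and $0<\nu\le1/(\sigma+2)$ such that, if $r\ge0$, $u_0=1$ in $B_r$ and $u_0\ge\beta_1$ in $B_{r+\rho_1}$, then
$$
u(t)\ge1-e^{-\nu(r+t)}\ \text{ in }B_{\nu(r+t)},\qquad\text{whenever }r+t\ge1/\nu.
$$
\end{lemma}

\begin{proof}
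Take $c=\sigma/2$, $\beta_1\ge k_0$ and $\rho_1$ as in Theorem \ref{speed}. We may assume that $u_0$ is radial. In $|x|<\varrho:=r+ct$ the function $y=1-u^\e$ satisfies $y_t\le\dv(D\nabla y)-\mu y$, with $0\le D\le M$. Let $\psi=(e^{\lambda(\varrho-|x|)}-1)_+$, where $M\lambda^2+c\lambda<\mu$. Then
$$
\frac12\frac{d}{dt}\int y^2\psi^2\le\int y^2\big(\psi\psi_t+M|\nabla\psi|^2-\mu\psi^2\big)\le C\varrho^N,
$$
and $y\psi=0$ at $t=0$. Since $y$ increases with $|x|$, integration over $B_{2\varrho/3}\setminus B_{\varrho/3}$ gives $y^2\le Ct\,(e^{\lambda\varrho/3}-1)^{-2}$ in $B_{\varrho/3}$.
\end{proof}

\section{Radial solutions}\label{RAD}

Let $w_\ell(t)=S_t\one_{B_\ell}$, and write $R_\ell=R_{w_\ell}$. We denote by $\CC$ the class of radial invading solutions $v$ such that $v(0)\le w_\rho(T)$ for some $\rho,T\ge0$. It is invariant under forward time shifts, and $R_v(t,k)/t\to\sigma$ for $v\in\CC$, by Theorem \ref{speed}. We define
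$$
m(t)=R_{\rho_1}(t,1/2).
$$
This section is devoted to the following result.

\begin{proposition}\label{radial}
As $t\to\infty$, $m(t+\tau)-m(t)\to\sigma\tau$ locally uniformly in $\tau$. For every $v\in\CC$ there is a constant $c_v$ such that
$$
R_v(t,k)-m(t)\to c_v+X(k),\qquad\text{locally uniformly in }k\in(0,1).
$$
\end{proposition}

Given a radial $\varphi\in\X$ and $\ell\ge0$, let $\varphi^\ell$ be the radial function with radii $R_\varphi+\ell$, and put $z_\ell(t)=S_t\varphi^\ell$. The choice $\varphi=0$ gives $z_\ell=w_\ell$. The map $\ell\mapsto z_\ell(t)$ is continuous in $L^1$. Since $\varphi^{\ell-h}(\cdot-y)\le\varphi^\ell$ for $|y|\le h$, comparison gives
\begin{equation}\label{sep}
R_{z_{\ell-h}}\le(R_{z_\ell}-h)_+,\qquad0\le h\le\ell.
\end{equation}
We also write $\Per(v,k_1)=N\omega\int_{k_1}^1R_v^{N-1}\one_{\{R_v>0\}}\,dk$.

Our first lemma says that a small deficit of mass behind the front never costs more than a small displacement.

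\begin{lemma}\label{mono}
Let $v$ be a radial solution on a time interval $I$ with first point $t_0$, such that $z_\ell(t_0)\succ v(t_0)$ for $0\le\ell\le\bar\ell$. Let $k_1\in[k_0,1)$, $b>0$ and
$$
P_\ell(t)=\int(z_\ell(t)-v(t))_+\,dx,\qquad\Psi(t)=\max_{0\le\ell\le\bar\ell}\Big\{\ell-\frac{P_\ell(t)}b\Big\}.
$$
Suppose that $\Psi(t_0)>0$, and that $\Per(v(t),k_1)>b$ whenever $\Psi(t)>0$. Then $\Psi$ is nondecreasing and, for $\ell\le\Psi(t)$,
$$
R_{z_\ell}(t,\cdot)\le R_v(t,\cdot)\ \text{ in }(0,k_1),\qquad P_\ell(t)\le b\,(\bar\ell-\Psi(t)).
$$
If $I$ is unbounded, then $P_\ell(t)\to0$ for $\ell\le\Psi(t_0)$.
\end{lemma}

\begin{proof}
Fix $t$ with $\Psi(t)>0$ and let $\ell$ be a maximizer, so that $\ell\ge\Psi(t)>0$. We claim that $R_{z_\ell}\le R_v$ in $(0,k_1)$. Otherwise the opposite strict inequality holds on an interval of such levels. By continuity in $L^1$, there is $\ell'<\ell$ with $R_{z_{\ell'}}>R_v$ at some level below $k_1$. By Lemma \ref{cross}, $R_{z_{\ell'}}\ge R_v$ in $(k_1,1)$. By \eqref{sep}, $R_{z_\ell}>R_v$ at all the levels in $(k_1,1)$ where $R_v>0$. Then \eqref{layer}, \eqref{sep} and Fatou's lemma give
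$$
\liminf_{h\downarrow0}\frac{P_\ell-P_{\ell-h}}h\ge\Per(v(t),k_1)>b,
$$
which contradicts the maximality of $\ell$.

Since $\dot f<0$ in $[k_1,1]$, the claim and \eqref{layer} show that $\int_{\{z_\ell>v\}}(f(z_\ell)-f(v))\le0$ at time $t$. This integral is continuous in time, so \eqref{kato} gives $\Psi(t+\tau)\ge\Psi(t)-o(\tau)$ as $\tau\downarrow0$. As $\Psi$ is continuous, it is nondecreasing. The two inequalities in the statement hold for the maximizer, hence for smaller values of $\ell$. Finally, for $\ell\le\Psi(t_0)$ the first of them and \eqref{kato} give $P_\ell'\le-\mu P_\ell$.
\end{proof}

The second lemma is a converse of \eqref{sep}, uniform in time.

\begin{lemma}\label{shift}
Given $\bar h$ and $\eta>0$, the following holds for all large $\rho$. Suppose that $z_0(t)=S_t\varphi$ satisfies, for all $t\ge0$,
\begin{equation}\label{big}
z_0(t)\ge1-e^{-\nu(\rho+t)}\ \text{ in }B_{\nu(\rho+t)},\qquad R_{z_0}(t,1/2)\le(\rho+t)/\nu.
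\end{equation}
Then, for $0\le h\le\bar h$ and $t\ge0$,
$$
R_{z_h}\le R_{z_0}+h+\eta\ \text{ in }(0,1-\eta),\qquad\omega\int_0^1\big(R_{z_h}^N-(R_{z_0}+h+\eta)^N\big)_+dk\le\eta.
$$
\end{lemma}

By Theorem \ref{speed} and Lemma \ref{expo}, \eqref{big} holds for $\varphi=\one_{B_\ell}$ and $\rho=\ell-\rho_1$ when $\ell$ is large.

\begin{proof}
We may assume $\eta\le1-k_0$. Let $\bar\ell=h+\eta/2$ and $\delta_n=2e^Le^{-\nu(\rho+n)}$. Let $v$ start from $\varphi^{\bar\ell}$ and evolve by $S_t$, except that at each integer time $n\ge0$ it is replaced by $\min\{v,1-\delta_n\}$. Put
$$
\xi(t)=\bar\ell+\int_0^t\frac{4M(N-1)(\bar h+1)}{\nu^2(\rho+\tau)^2}\,d\tau,
$$
which is at most $h+\eta$ for large $\rho$. We first show that
\begin{equation}\label{vz}
R_v\le R_{z_0}+\xi.
\end{equation}
This holds at $t=0$ and is preserved by truncation. Assume it at time $n$, and let $v^\e$ and $z^\e$ be the viscous solutions on $[n,n+1]$ starting from $v(n)$ and $z_0(n)$. The function $\tilde v=v^\e(t,|x|+\xi(t))$ satisfies
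$$
\NN^\e[\tilde v]\le|\nabla\tilde v|\Big(\frac{M(N-1)\xi}{|x|^2}-\xi'\Big)\le0,\qquad|x|\ge\nu(\rho+t)/2.
$$
In the remaining ball, $\tilde v\le1-e^{-L}\delta_n\le z^\e$ for small $\e$, by \eqref{big} and \eqref{unif}. Hence $\tilde v\le z^\e$, and \eqref{vz} follows.

Initially $z_\ell\le v$ for $\ell\le\bar\ell$, so $z_\ell\succ v$. Truncation preserves this relation, because it only replaces $R_v$ by $0$ at the top levels. We apply Lemma \ref{mono} on each interval $[n,n+1)$, with $k_1=1-\eta$ and $b=\min\{1,\omega\eta/4\}$. Its hypothesis is satisfied: if $\Psi(t)>0$ then $P_0(t)\le\bar h+1$, so \eqref{big} forces $R_v(t,1-\eta/2)\ge1$ for large $\rho$, and $\Per(v(t),k_1)>b$.

Before the first truncation $\Psi=\bar\ell$. By \eqref{vz} and \eqref{big}, the truncation at time $n$ removes a mass of at most $C\delta_n(\rho+n)^N$. For large $\rho$ the sum of these masses is less than $b\eta/4$, so $\Psi\ge h+\eta/4$ at all times. Therefore $R_{z_h}\le R_v$ in $(0,1-\eta)$ and $P_h\le\eta$. We conclude by \eqref{vz}.
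\end{proof}

For $v\in\CC$ we now take $z_\ell=w_\ell$, so that $P_\ell=\int(w_\ell-v)_+$, and we define
$$
\Lambda(v)=\sup\{\ell\ge0:\ P_\ell(t)\to0\text{ as }t\to\infty\}.
$$

\begin{lemma}\label{lock}
For $v\in\CC$, $\Lambda(v)$ is finite and $\Lambda(v(\cdot+T))\to\infty$ as $T\to\infty$. For each $\eta\in(0,1/2)$ there is $\ell_\eta$, independent of $v$, such that $\Lambda=\Lambda(v)\ge\ell_\eta$ implies
$$
|R_v(t,k)-R_\Lambda(t,k)|\le\eta\qquad\text{for }\eta\le k\le1-\eta\text{ and all large }t.
$$
\end{lemma}

\begin{proof}
\emph{Step 1.} Let $\Sigma(t)=N\omega(\sigma t)^{N-1}$ and $p_\ell=P_\ell/\Sigma$. Fix $k_1\in[k_0,1)$. Since $\liminf\Per(v(t),k_1)/\Sigma(t)\ge1-k_1$, Lemma \ref{mono} applies on $[t_0,\infty)$ with $b=(1-k_1)\Sigma(t_0)/2$, for every large $t_0$. Thus
\begin{equation}\label{gain}
0<\ell'\le\ell-\frac{2p_\ell(t_0)}{1-k_1}\ \Longrightarrow\ \Lambda\ge\ell'\ \text{ and }\ R_{\ell'}\le R_v\text{ in }(0,k_1)\text{ for }t\ge t_0.
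\end{equation}
In particular, if $\ell<\Lambda$ and $k_1<1$, then $R_\ell\le R_v$ in $(0,k_1)$ for large $t$.

Let $v(0)\le w_\rho(T)$ and $\rho<\ell<\Lambda$. By \eqref{sep}, $R_\rho(t+T,1/2)\ge R_\rho(t,1/2)+\ell-\rho$ for all large $t$. Hence $\ell-\rho\le\sigma T$, and $\Lambda$ is finite. Next, for fixed $\ell$ we have $\int(\one_{B_{\ell+1}}-v(T))_+\to0$ as $T\to\infty$. Lemma \ref{mono}, with $k_1=k_0$ and $b=\omega(1-k_0)/2$, gives $\Lambda(v(\cdot+T))\ge\ell$ for large $T$.

\emph{Step 2.} Let $\gamma>0$ be small in terms of $\eta$, and $\ell_0=\Lambda-\gamma$. We take $\ell_\eta$ so large that Lemma \ref{shift} applies to $\one_{B_{\ell_0}}$, with $\bar h=1$ and with $\gamma$ in place of $\eta$. In the rest of the proof $t$ is large, and constants depend only on $N$, $a$ and $f$. For $0\le h\le1$ we have
\begin{equation}\label{two}
R_{\ell_0}\le R_v,\qquad h\le R_{\ell_0+h}-R_{\ell_0}\le h+\gamma\qquad\text{in }(0,1-\gamma).
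\end{equation}
Consider the crossing level $\bar k(t,h)=\sup\{k:R_v(t,k)>R_{\ell_0+h}(t,k)\}$, which is nonincreasing in $h$. Let $\delta(t,k)$ be the measure of $\{h\in(0,1):k<\bar k(t,h)\}$. By Lemma \ref{cross} and \eqref{two}, $\delta\le\min\{R_v-R_{\ell_0},1\}\le\delta+\gamma$ in $(0,1-\gamma)$. It follows that
$$
\int_0^1\Big|\frac\omega\Sigma\big(R_{\ell_0+h}^N-R_v^N\big)_+-(h-\delta)_+\Big|\,dk\le C\gamma.
$$
Indeed, in $[\gamma,1-\gamma]$ all the radii are $\sigma t(1+o(1))$. In $(0,\gamma)$ we use \eqref{two} and Theorem \ref{speed}(1). In $(1-\gamma,1)$ we insert the radii $R_{\ell_0}+h+\gamma$ and $R_{\ell_0}$, and we use the integral bound of Lemma \ref{shift} and $P_{\ell_0}\to0$. By \eqref{layer} and Fubini's theorem,
\begin{align}
p_{\ell_0+h}(t)&=\int_0^h\big(1-\bar k(t,h')\big)\,dh'+O(\gamma),\label{p1}\\
\frac1\Sigma\int_{\{w_{\ell_0+1}>v\}}\big(f(w_{\ell_0+1})-f(v)\big)\,dx&=-\int_0^1f(\bar k(t,h))\,dh+O(\gamma).\label{p2}
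\end{align}

\emph{Step 3.} Let $k_*=1-(1-k_0)/4$. If $\bar k(t,h)>k_*$, then \eqref{p1}, and \eqref{gain} with $k_1=k_0$, give $\Lambda\ge\ell_0+h/2-C\gamma$. Hence $\bar k(t,h)\le k_*$ for $h\ge C_1\gamma$.

Put $q=1-p_{\ell_0+1}=\int_0^1\bar k\,dh+O(\gamma)$ and $\vartheta=\eta^2/7$. Suppose $q(t)\ge2\vartheta$. For small $\gamma$, the set of $h$ with $\vartheta/2\le\bar k(t,h)\le k_*$ then has measure at least $\vartheta/2$. By \eqref{kato} and \eqref{p2}, the lower right derivative of $q$ at $t$ is at least
$$
\frac\vartheta2\min_{[\vartheta/2,k_*]}f-C\gamma,
$$
which is a positive constant for small $\gamma$. So $q$ would grow without bound, whereas $q\le1$.

Therefore $q<2\vartheta$ for all large $t$, and $\bar k(t,\eta/2)\le6\vartheta/\eta<\eta$. This means that $R_{\ell_0}\le R_v\le R_{\ell_0+\eta/2}$ in $[\eta,1-\eta]$, and \eqref{two} ends the proof.
\end{proof}

\begin{proof}[Proof of Proposition \ref{radial}]
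\emph{Increments.} Fix $\tau>0$ and a small $\eta$. Write $\Lambda_T=\Lambda(v(\cdot+T))$, with $T$ large, and $h=\Lambda_{T+\tau}-\Lambda_T$. By Lemma \ref{lock}, for large $t$ and $\eta\le k\le1-\eta$,
$$
R_v(t+T+\tau,k)-R_v(t+T,k)=R_{\Lambda_T+h}(t,k)-R_{\Lambda_T}(t,k)+O(\eta).
$$
As $R_v/t\to\sigma$, the number $\sigma\tau$ lies between the lower and upper limits of the left side. By \eqref{sep}, $0<h\le\sigma\tau+1$. By Lemma \ref{shift}, the right side is then $h+O(\eta)$. Hence $h=\sigma\tau+O(\eta)$, and
\begin{equation}\label{incr}
R_v(t+\tau,k)-R_v(t,k)\to\sigma\tau,\qquad\text{locally uniformly in }k.
\end{equation}
For fixed $k$ the convergence is also locally uniform in $\tau$. This is the uniform convergence theorem \cite[Theorem 1.2.1]{BGT}: if $g$ is measurable and $g(t+\tau)-g(t)\to0$ for each $\tau$, then this holds uniformly for bounded $\tau$.

\emph{Phase.} Let $\tilde v\in\CC$, with associated numbers $\tilde\Lambda_T$. Since $\Lambda_{T+1}-\Lambda_T\to\sigma$, there are arbitrarily large $T,\tilde T$ with $0\le\Lambda_T-\tilde\Lambda_{\tilde T}\le\sigma+1$. Lemmas \ref{lock} and \ref{shift} and \eqref{incr} give, for large $t$ and $\eta\le k\le1-\eta$,
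$$
R_v(t,k)-R_{\tilde v}(t,k)=\Lambda_T-\tilde\Lambda_{\tilde T}-\sigma(T-\tilde T)+O(\eta).
$$
As $\eta$ is arbitrary, the left side converges. In particular $R_v(t,1/2)-m(t)$ has a limit $c_v$.

\emph{Shape.} Fix $0<k_1<k_2<1$ and a small $\eta$. Let $Y$ be the limit \eqref{Y} for $V^\e_{\sigma+\eta,1-\eta,0}$, and let $J(t)$ be the infimum of $R_v(t,\cdot)-Y$ over $[k_1,1-\eta)$. By \eqref{incr}, $J(t+1)-J(t)\to\sigma$. We claim that
\begin{equation}\label{touch}
R_v(t,k_1)-Y(k_1)<J(t)+4\eta\qquad\text{for large }t.
\end{equation}
Suppose this fails at a large $t_0$. Choose $k'<k_1$ with $Y(k')\le Y(k_1)+\eta$. On $[t_0,t_0+1]$ take the subsolution $(B1)$ with
$$
\xi(t)=J(t_0)-\eta/4+(\sigma+\eta/2)(t-t_0),
$$
restricted to $\{W>k'\}$. For small $\e$ it is below $v$ at time $t_0$. By \eqref{incr}, the boundary of this region stays in $|x|\le R_v(t,k_1)-\eta$. By \eqref{unif}, the viscous solution starting from $v(t_0)$ exceeds $k'$ there. Comparison gives $J(t_0+1)\ge J(t_0)+\sigma+\eta/4$, a contradiction. From \eqref{touch} and \eqref{YX},
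$$
\limsup_{t\to\infty}\big(R_v(t,k_1)-R_v(t,k_2)\big)\le X(k_1)-X(k_2)+C\eta.
$$

For the opposite bound let $Y$ correspond to $V^\e_{\sigma-\eta,1,\eta}$, and let $J(t)$ be the supremum of $R_v(t,\cdot)-Y$ over $[k_1,1)$. Now $Y$ is continuous at $1$ and $R_v$ is monotone in $k$, so again $J(t+1)-J(t)\to\sigma$. Suppose that $R_v(t_0,k_1)-Y(k_1)\le J(t_0)-4\eta$ at a large $t_0$. Choose $k'>k_1$ with $Y(k')\ge Y(k_1)-\eta$, and use $(B2)$ with $\xi(t)=J(t_0)+\eta/4+(\sigma-\eta/2)(t-t_0)$. The boundary of $\{W>k'\}$ stays in $|x|\ge R_v(t,k_1)+\eta$, and we get the contradiction $J(t_0+1)\le J(t_0)+\sigma-\eta/4$.

Letting $\eta\to0$, we obtain $R_v(t,k_1)-R_v(t,k_2)\to X(k_1)-X(k_2)$. The convergence is locally uniform, because $R_v$ is monotone in $k$ and $X$ is continuous.
\end{proof}

\section{Convergence to the minimal wave}\label{CONV}

We can now remove the symmetry assumption.

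\begin{theorem}\label{main}
Suppose $(H_f)$ and $(H_a)$. There is a function $m$, depending only on $N$, $a$ and $f$, with $m(t+\tau)-m(t)\to\sigma_s\tau$ and the following property. Let $u$ be an invading solution of \eqref{rd} whose datum is supported in $B_{\rho_0}$. Then there is a function $\zeta:\mathbb S^{N-1}\to\RR$, with Lipschitz constant at most $\sqrt2\rho_0$, such that for every $\eta>0$ and all large $t$,
\begin{equation}\label{conv}
U(z+\eta)-\eta\le u(t,x)\le U(z-\eta)+\eta\ \text{ in }\RR^N,\qquad z=|x|-m(t)-\zeta\Big(\frac x{|x|}\Big).
\end{equation}
If $U$ is continuous, $u(t,x)-U(z)\to0$ in $L^\infty(\RR^N)$.
\end{theorem}

\begin{proof}
Fix $\theta\in\mathbb S^{N-1}$, $K>0$ and $\eta\in(0,1/2)$, and put $h=2K+\rho_0^2/K$. For $y\in B_{\rho_0}$,
$$
|K\theta-y|+|K\theta+y|\le2\sqrt{K^2+\rho_0^2}\le h.
$$
So \eqref{refl} applies whenever $|x-K\theta|\le r$ and $|x'+K\theta|\ge r+h$. Given $T$, let $\varphi$ be the radial function whose value at radius $r$ is $\essinf_{B_r(K\theta)}u(T)$. Then
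\begin{equation}\label{trap}
\varphi(x-K\theta)\le u(T,x)\le\varphi^h(x+K\theta).
\end{equation}
Since $u$ is invading, $u(t_1)\ge\beta_1$ in $B_{\rho_1}(K\theta)$ for some $t_1$. For $T>t_1$,
$$
S_{T-t_1}(\beta_1\one_{B_{\rho_1}})\le\varphi\le w_{\rho_0+K}(T).
$$
Hence $v(t)=S_t\varphi$ belongs to $\CC$, and it satisfies \eqref{big} with $\rho=T-t_1$ when $T$ is large. We fix $T$ so that Lemma \ref{shift} applies. By \eqref{trap}, for $t\ge T$ and $k<1-\eta$,
$$
B_R(K\theta)\subset\{u(t)>k\}\subset B_{R+h+\eta}(-K\theta),\qquad R=R_v(t-T,k).
$$

By Proposition \ref{radial}, $R+K=m(t)+X(k)+c+o(1)$ for a constant $c=c(\theta,K,\eta)$. The ray of direction $\theta'$ leaves these two balls at distances $m(t)+X(k)+c_\mp+o(1)$ from the origin, uniformly in $\theta'$, where
$$
c_-=c-\frac K2|\theta-\theta'|^2,\qquad c_+=c+\frac K2|\theta-\theta'|^2+\frac{\rho_0^2}K+\eta.
$$
Fix $\theta'$ and let $(\theta,K,\eta)$ vary. Every inner ball lies in every outer ball, so any two of the intervals $[c_-,c_+]$ meet. For $\theta=\theta'$ they can be made arbitrarily short. Thus they have exactly one common point, which we call $\zeta(\theta')$. It satisfies
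$$
|\zeta(\theta')-\zeta(\theta)|\le\frac K2|\theta-\theta'|^2+\frac{\rho_0^2}K\qquad\text{for all }K>0,
$$
which is the Lipschitz bound.

Finally, take $K=\rho_0^2/\eta$ and cover the sphere by finitely many caps $K|\theta-\theta'|^2<\eta$. On each of them $c_+-c_-\le3\eta$. Hence, for each $k<1-\eta$ and large $t$,
$$
\{z<X(k)-4\eta\}\subset\{u(t)>k\}\subset\{z<X(k)+4\eta\}.
$$
As $\eta$ is arbitrary, a finite number of levels gives \eqref{conv}.
\end{proof}

\begin{remark}
For $N\ge2$ the function $\zeta$ cannot in general be removed by a translation, even for linear diffusion \cite{R}.
\end{remark}

\section{The position of the front for regular fluxes}\label{LOG}

In this section we assume $(H_r)$ and $(H_c)$, and that $f$ and the odd extension of $a$ in $s$ are smooth. Then $H^\e$ decreases to a continuous function $\HH$, which vanishes for $V\ge a_+(u)$. The function $\V$ is positive in $(0,1)$ and solves $\dot\V=\sigma-f\HH(u,\V)$, see \cite[Sections 3 and 4]{AC}. For large $|z|$ the profile $U$ is a smooth solution of
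\begin{equation}\label{curved}
\big(a^\e(\Phi,\Phi')\big)'+c\,\Phi'+\kappa\,a^\e(\Phi,\Phi')+f(\Phi)=0
\end{equation}
with $\e=\kappa=0$ and $c=\sigma$. The parameter $\kappa$ will stand for the curvature.

Let $d=\partial_sa(0,0)$. Since $U$ is positive, the origin is not a focus of \eqref{curved}, so $\sigma^2\ge4d\dot f(0)$. The wave is {\bf pushed} if this inequality is strict. Otherwise the origin is a degenerate node, and $U(z)\sim A_0z^je^{-\sigma z/2d}$ as $z\to\infty$, with $A_0>0$. In this case the wave is {\bf pulled} if $j=1$ and {\bf pushmi-pullyu} if $j=0$.

For pushed waves we need a transversality condition.
\begin{itemize}
\item[$(H_t)$] Either $\V<a_+$ in $[0,1]$, or $a=D(u)\phi(s)$ with $\phi(\infty)=1$ and $\dot D\ne\sigma_s$ at the levels where $\V=D$.
\end{itemize}
Under this condition we define
$$
E(u)=\exp\int_{1/2}^uf(k)\,\partial_V\HH(k,\V(k))\,dk,\qquad d_*=\frac{\int_0^1E\,\V\,\HH(u,\V)\,du}{\int_0^1E\,du}.
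$$
The integrals converge, as we check below. The product $\V\HH$ is the diffusivity $a/s$ along the wave, and it is zero inside the jumps.

\begin{theorem}\label{log}
The function $m(t)-\sigma_st+\Gamma\log t$ has a finite limit as $t\to\infty$, where
$$
\Gamma=\frac1{\sigma_s}\begin{cases}(N+2)\,d,&\text{if the wave is pulled},\\ N\,d,&\text{if it is pushmi-pullyu},\\(N-1)\,d_*,&\text{if it is pushed and $(H_t)$ holds}.\end{cases}
$$
\end{theorem}

We first build the profiles that enter the barriers. Fix a large $z_1$, and let $k_1=U(z_1)$ and $k_2=U(z_1+2)$. For $(c,\kappa)$ near $(\sigma,0)$, with $\kappa\ge0$, consider on $[k_2,1]$ the problem
\begin{equation}\label{odek}
\dot V=c-(f-\kappa V)H^\e(u,V),\qquad V(1)=0.
\end{equation}
As before $V\le\sqrt{ML}(1-u)$. So $f-\kappa V\ge f/2$, and $(f-\kappa V)H^\e$ is decreasing in $V$. Hence the solution is unique, converges as $\e\to0$, and is Lipschitz in $(c,\kappa)$ uniformly in $\e$. The same holds, on compact subsets of $[k_2,1)$, for the position
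$$
\int_k^{k_1}H^\e\,du=\int_k^{k_1}\frac{c-\dot V}{f-\kappa V}\,du,
$$
since $\dot V$ can be eliminated by differentiating $\int_0^{V(u)}(f(u)-\kappa y)^{-1}dy$.

Let $\Phi^\e(z;c,\kappa)$, for $z\le z_1+1$, be the corresponding solution of \eqref{curved} with $\Phi^\e(z_1)=k_1$, and let $\Phi^0$ be its limit. We have just shown that $|\partial_{c,\kappa}\Phi^\e|\le C|\Phi^\e_z|$ for bounded $z$, even across the jumps. As $z\to-\infty$ the orbit lies on the unstable manifold of the saddle $(1,0)$. There $1-\Phi^\e$, $\Phi_z^\e$, $\Phi_{zz}^\e$ and $\partial_{c,\kappa}\Phi^\e$ decay exponentially, uniformly in the parameters.

For $z\ge z_1$ we use a solution $\Theta(z;c,\kappa)$ of \eqref{curved} with $\e=0$ and $\Theta(z_1)=k_1$. In the pushed case it is the one on the strong stable manifold of the origin. In the other cases it is the continuation of $\Phi^0$.

\begin{lemma}\label{match}
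If the wave is pushed, $(H_t)$ holds and $c=\sigma-d_*\kappa$, then $\Theta-\Phi^0=O(\kappa^2)$ in $C^2[z_1,z_1+1]$.
\end{lemma}

\begin{proof}
For small $u$ and $c$ near $\sigma$, solutions of $\dot V=c-f\HH$ can cross the line $V=\sigma u/2$ only upwards. Since $\V_c(0)>0$ for $c<\sigma$, we get $\V\ge\sigma u/2$ near $0$. So $U$ lies on the strong stable manifold. If $\lambda_-<\lambda_+$ are the roots of $d\lambda^2-\sigma\lambda+\dot f(0)$, then $uf\,\partial_V\HH\to-\lambda_-/\lambda_+>-1$ as $u\to0$. Thus $E$ is integrable at $0$ and $uE\to0$. Note also that $E$ is nonincreasing.

Both invariant manifolds depend smoothly on $(c,\kappa)$. This dependence persists across a level where $\V=D$. Indeed, $\HH=h(y)$ with $y=V/D$ and $h$ continuous and monotone, and
$$
D\dot y=c-\dot Dy-(f-\kappa Dy)h(y).
$$
By $(H_t)$ the right side is not zero at such a level. So these levels are finitely many, and near them we can take $y$ as the independent variable. The resulting equation is continuous in $y$ and smooth in $(u,c,\kappa)$. This also shows that $\partial_V\HH$ is integrable there, and that the variation $Z$ of $V$ in a direction $(\delta c,\delta\kappa)$ is continuous.

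From \eqref{odek}, $\frac d{du}(EZ)=E\,(\delta c+\V\HH\,\delta\kappa)$. We have $Z(1)=0$ on the unstable manifold, and $Z=O(u)$ on the strong stable one. So the first variation of the gap between them at $u=k_1$ is a multiple of $\int_0^1E\,(\delta c+\V\HH\,\delta\kappa)\,du$. It vanishes when $\delta c=-d_*\delta\kappa$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{log}]
For $t\ge T$, with $T$ large, put
$$
c(t)=\sigma-\frac\Gamma t,\qquad\kappa(t)=\frac{N-1}{\sigma t},\qquad m_\pm(t)=\sigma t-\Gamma\log t\pm\int_T^t\tau^{-9/8}d\tau.
$$
We construct functions $u^\pm$ of $t$ and $z=|x|-m_\pm(t)$ such that $\pm\NN^\e[u^\pm]\ge0$ where $0<u^\pm<1$. This will hold on any interval $[T,T']$ provided $\e$ is small in terms of $T'$, and $T$ will not depend on $T'$. So we may assume that $\e\le t^{-2}$, and that $\Phi^\e-\Theta=O(t^{-2})$ in $C^2[z_1,z_1+1]$.

Let $\Phi$ be obtained by joining $\Phi^\e$ and $\Theta$, with parameters $(c(t),\kappa(t))$, by a fixed cutoff on $[z_1,z_1+1]$. We have $|c'|+|\kappa'|\le Ct^{-2}$, and $|(N-1)/|x|-\kappa|\le C(|z|+\log t)t^{-2}$ for $|x|\ge\sigma t/4$. Hence, on every bounded interval of $z$,
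\begin{equation}\label{middle}
\NN^\e[\Phi]=\big(\pm t^{-9/8}+O(t^{-2}\log t)\big)|\Phi_z|.
\end{equation}
It remains to correct $\Phi$ at both ends. Let $K>z_1+1$ be large, and let $\chi$ be a smooth step from $0$ in $(-\infty,0]$ to $1$ in $[1,\infty)$.

\emph{Behind the front.} We cut $\Phi$ off to the constant $1$ near $z=-\sigma t/2$, which produces an exponentially small error. Then we add $\pm t^{-3/2}\chi(-z-K)$. For $z\le-K-1$ this term contributes $\pm t^{-3/2}(|\dot f(1)|+o(1))$ to $\NN^\e$, as $K,T\to\infty$. The term $\pm t^{-9/8}|\Phi_z|$ has the same sign, and the others are $O(t^{-2}\log t)$. On $[-K-1,-K]$ the error $O(t^{-3/2})$ is absorbed by \eqref{middle}.

\emph{Ahead of a pushed front.} We add $\pm t^{-3/2}\chi(z-K)e^{-\lambda z}$, with $\lambda=\sigma/2d<\lambda_+$. For $z\ge K+1$ this contributes
$$
\pm t^{-3/2}e^{-\lambda z}\big(\sigma^2/4d-\dot f(0)+o(1)\big),
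$$
while the terms without a favorable sign are $O(t^{-2}\log t)e^{-\lambda z}$. On $[K,K+1]$ we use \eqref{middle} again.

\emph{Ahead of the front in the other cases.} We rescale so that $d=\dot f(0)=1$ and $\sigma=2$. Then $\Gamma=N/2+j$ and
$$
\alpha_0:=c+\kappa-2=-\frac{2j+1}{2t}.
$$
Before fixing $z_1$ we translate $U$ so that $\psi_*=e^zU=A_0z^j+O(z^2e^{-z})$. The function $\psi=e^z\Theta$ solves
\begin{equation}\label{psi}
\psi''=\alpha_0(\psi-\psi')+e^zQ(\Theta,\Theta';c,\kappa),
\end{equation}
where $Q$ is smooth and vanishes to second order at $\Theta=\Theta'=0$.

We work first in $z_1\le z\le2t^{1/4}$. Let $y$ be the difference of two such functions $\psi$, whose parameters are within $O(1/t)$ of $(2,0)$ and at distance $\varpi$ from each other. As long as both functions and their derivatives are $O(z^j)$,
$$
|y''|\le C(t^{-1}+e^{-z/2})(|y|+|y'|)+C\varpi z^j,\qquad|y(z_1)|+|y'(z_1)|\le C\varpi.
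$$
Gronwall's inequality for $|y|/z+|y'|$ gives $|y|+z|y'|\le C\varpi z^{j+2}$. So the a priori bound persists, $\psi-\psi_*=O(z^{j+2}/t)$ and $\psi_t=O(z^jt^{-3/2})$. Consequently \eqref{middle} holds in this range, with $O(t^{-3/2})$ in place of $O(t^{-2}\log t)$. Going back to \eqref{psi},
$$
(\psi-\psi_*)''=\alpha_0A_0z^j+O\big((j+e^{-z/2})\,t^{-1}+z^{j+2}t^{-2}\big).
$$
Since $(j+1)(j+2)=2(2j+1)$ for $j=0,1$, two integrations give
\begin{equation}\label{overlap}
\psi=A_0z^j\Big(1-\frac{z^2}{4t}\Big)+O\Big(\frac{z^{j+1}}t\Big),\qquad t^{1/4}\le z\le2t^{1/4},
\end{equation}
with error $O(z^j/t)$ for the first derivative.

For $z\ge t^{1/4}$ we use $e^{-z}\psi_\pm$, where
$$
\psi_\pm=\psi_0\,G_\pm(z^2t^{-3/2}),\qquad\psi_0=A_0z^je^{-z^2/4t},\qquad G_+(g)=e^g,\quad G_-(g)=1-g.
$$
The linear part of $e^z\NN^0[e^{-z}\psi]$ is $\psi_t-\psi_{zz}+\alpha(\psi-\psi_z)$, with
$$
\alpha=m_\pm'+\frac{N-1}{|x|}-2=\alpha_0\pm t^{-9/8}+O(zt^{-2}),\qquad|\alpha|\le C/t.
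$$
Now $\partial_t\psi_0-\partial_z^2\psi_0+\alpha_0\psi_0=0$, and $g=z^2t^{-3/2}$ satisfies
$$
g_t-g_{zz}-2g_z\,\partial_z\log\psi_0=\tfrac12z^2t^{-5/2}-(4j+2)t^{-3/2}.
$$
The nonlinear terms carry an extra factor $e^{-z/2}$. Hence, where $G_\pm>0$,
\begin{align*}
\pm\frac{e^z}{\psi_0}\NN^\e[e^{-z}\psi_\pm]&\ge t^{-9/8}G_\pm+|G_\pm'|\Big(\tfrac12z^2t^{-5/2}-C\big(t^{-5/4}+zt^{-2}+z^2t^{-3}\big)\Big)\\
&\ge t^{-9/8}G_\pm+|G_\pm'|\Big(\tfrac14z^2t^{-5/2}-C't^{-5/4}\Big).
\end{align*}
This is positive, because $G_+'=G_+$, and because either $G_-\ge1/2$ or $z^2t^{-5/2}\ge1/(2t)$. We join $\psi$ to $\psi_\pm$ with the cutoff $\chi(zt^{-1/4}-1)$. By \eqref{overlap} this adds an error $O(t^{-5/4})z^je^{-z}$, which is absorbed by the term of order $t^{-9/8}$.

\emph{Conclusion.} In all cases $u^-\le u^+$ at time $T$, the positive part of $u^-$ has compact support, and $\{u^\pm>k_1\}$ is the ball of radius $m_\pm+z_1$. Let $\e\to0$. The solution starting at time $T$ from the limit of $(u^-)_+$ is invading, and its set $\{u>k_1\}$ lies between these two balls for all $t\ge T$. By Theorem \ref{main}, $m_-(t)\le m(t)+C_T+o(1)\le m_+(t)$ for a constant $C_T$. So the oscillation at infinity of $m(t)-\sigma t+\Gamma\log t$ is at most $16T^{-1/8}$, and $T$ is arbitrarily large.
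\end{proof}

\section{Classic and flux-saturated fronts}\label{JUMP}

Theorem \ref{main} does not decide whether the solution itself has jumps. Under $(H_r)$ and $(H_c)$, $\V_c$ is continuous and strictly decreasing in $c$, and a classic wave of speed $c\ge\sigma_s$ exists exactly when $\V_c<a_+$ \cite[Sections 2 and 3]{AC}. Therefore $\sigma_s<\sigma_r$ if and only if $\V>a_+$ on some interval. Examples are given in \cite[Section 7]{AC}.

\begin{theorem}\label{jump}
Suppose $(H_c)$, and let $u$ be as in Theorem \ref{main}.
\begin{enumerate}
\item Let $\V>a_+$ in $[k_1,k_2]\subset(0,1)$, with $k_1<k_2$, and let $\eta>0$. For all large $t_0$ and all $\theta\in\mathbb S^{N-1}$ there are a time $t'\in[t_0,t_0+\eta]$ and a point $x'$, within $\eta$ of
$$
x_0=\big(m(t_0)+\zeta(\theta)+X(k_1)\big)\theta,
$$
such that $u(t')\ge k_2$ in a ball with $x'$ on its boundary, and $u(t')\le k_1$ in an open cone with vertex $x'$.
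\item Let $a$ and $f$ be as in Section \ref{LOG}, and $\V<a_+$ in $[0,1]$. Then $u$ is smooth in $(T,\infty)\times\RR^N$ for some $T$.
\end{enumerate}
\end{theorem}

\begin{proof}
(1) By \eqref{contr} we can fix $\gamma>0$ and $\beta\in(k_2,1)$ so that $V=V^\e_{\sigma+2\gamma,\beta,0}\ge a_++\gamma$ in $[k_1,k_2]$ for small $\e$. There $H^\e\le\e/\gamma$, so $Y(k_1)=Y(k_2)$. Since $V\le V_\sigma^\e$, we also have $Y(k_1)-Y(k)\ge X(k_1)-X(k)$ for $k_1\le k\le\beta$.

Take the barrier $(B1)$ centered at $x_0-\varrho\theta$, whose level $k_1$ is the sphere of radius $\varrho-\delta+(\sigma+\gamma)(t-t_0)$. Here $\varrho$ is fixed and so large that $W$ is a subsolution, and $\delta>0$ is small. By Theorem \ref{main} and \eqref{unif}, if $t_0$ is large and then $\e$ is small, the sets $\{u^\e>k\}$ are as close as we wish, at bounded distance from $(t_0,x_0)$, to the half-spaces
$$
(x-x_0)\cdot\theta<\sigma(t-t_0)+X(k)-X(k_1).
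$$
Hence $W<u^\e$ in $\{W\ge k_1\}$ at time $t_0$. At time $t_0+3\delta/\gamma$ the sphere reaches a distance $2\delta$ beyond the half-space of level $k_1$, where $u^\e<k_1$. So there is a first time $t_\e$ at which $u^\e=k_1$ at a point $x_\e$ of the sphere. This point lies in a cap of height $3\delta$, so $|x_\e-x_0|\le C\sqrt\delta$.

By comparison, $u^\e(t_\e)\ge W(t_\e)$ inside the sphere. By \eqref{refl}, $u^\e(t_\e)\le k_1$ in a cone of fixed aperture with vertex $x_\e$. We pass to the limit along a subsequence and use $Y(k_1)=Y(k_2)$.

(2) We use the parabolic version of Savin's small perturbation theorem, due to Wang \cite[Corollary 1.2]{W}. Let $\varphi$ be a smooth solution of $u_t=F(D^2u,\nabla u,u)$ in a unit cylinder. Suppose that $F$ is elliptic, and that it is smooth and uniformly elliptic near the values of $(D^2\varphi,\nabla\varphi,\varphi)$. Then every solution close enough to $\varphi$ in $L^\infty$ satisfies a $C^{2,1/2}$ estimate in the half cylinder. The constants depend only on $N$ and on these local bounds for $F$ and $\varphi$.

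The functions $u^\e$ are smooth for $t>0$, and by $(H_r)$ their equations satisfy these hypotheses uniformly in $\e$. Consider a unit cylinder at a large time, and take $\e$ small. Let $z$ be as in \eqref{conv}, and let $K$ be a large constant. If $|z|\ge K$ at the center, then $u^\e$ is close to $\varphi\equiv0$ or $\varphi\equiv1$, by \eqref{conv}, \eqref{unif} and, near the origin, \eqref{refl}. If $|z|\le K$, then $u^\e$ is close to the planar wave given by $V^\e_\sigma$. Its profile converges smoothly to $U$ on bounded intervals, because $\V<a_+$. We obtain $C^{2,1/2}$ bounds independent of $\e$. So $u$ is a classic solution for large times, and it is smooth by Schauder theory.
\end{proof}

\begin{remark}
Theorem \ref{jump} leaves open the case in which $\V$ touches $a_+$ without exceeding it. In case (1), we do not prove that the jump set is a closed hypersurface at every large time.
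\end{remark}

\appendix

\section{Solutions of the Cauchy problem}\label{APP}

For $\e>0$ the flux $A(u,p)+\e p$ is strongly monotone in $p$ and has the form $Dp$, with $\e\le D\le M$. By the standard theory \cite{LSU}, each $u_0\in\X$ has a weak solution $0\le u^\e\le1$. It is continuous for $t>0$, and up to $t=0$ if $u_0$ is continuous. It is smooth for $t>0$ if $A$ and $f$ are smooth. The energy estimate with weight $e^{2|x|}$ bounds $e^{|x|}u^\e(t)$ in $L^2$ on bounded time intervals, uniformly in $\e$. It also gives $e^{|x|}\nabla u^\e\in L^2((0,T)\times\RR^N)$, so no terms at infinity appear below.

Let $u$ be a subsolution and $v$ a supersolution, and put $w=u-v$. We test with $T_\delta(w)=\min\{(w-\delta)_+/\delta,1\}$. By monotonicity in $p$ and $(H_a)$,
\begin{equation}\label{err}
T_\delta'(w)\big(A(u,\nabla u)-A(v,\nabla v)\big)\cdot(\nabla u-\nabla v)\ge-2M(1+|\nabla v|)\,|\nabla u-\nabla v|\,\one_{\{\delta<w<2\delta\}}.
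\end{equation}
The integral of the right side tends to zero with $\delta$. This proves \eqref{kato} for the viscous equation. For continuous $u$ and $v$ the argument applies in any space-time region on whose lateral boundary $u\le v$, since $T_\delta(w)$ vanishes near that boundary. This is the comparison principle used in the paper.

\begin{proof}[Proof of Proposition \ref{cauchy}]
Let $u=u^\e(t,x)$, $v=u^{\e'}(t,y)$ and $w=u-v$. Then
$$
w_t=(\dv_x+\dv_y)\big(A(u,\nabla u)-A(v,\nabla v)\big)+(\e\Delta_x+\e'\Delta_y)w+f(u)-f(v).
$$
We test with $T_\delta(w)\chi_r(x-y)$, where $\chi_r$ is a mollifier of radius $r$. The operator $\nabla_x+\nabla_y$ annihilates $\chi_r(x-y)$ and sends $w$ to $\nabla u-\nabla v$. Using \eqref{err} and letting $\delta\to0$,
$$
\frac d{dt}\iint w_+\chi_r\le L\iint w_+\chi_r+C\,\frac{\e+\e'}{r^2}\|u^\e(t)\|_{L^1}.
$$
By \eqref{kato}, the $L^1$ modulus of continuity of $u^{\e'}(t)$ is at most $e^{Lt}$ times that of $u_0$. Exchanging the roles of $\e$ and $\e'$, we find for $t\le T$
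$$
\|u^\e(t)-u^{\e'}(t)\|_{L^1}\le C_T\Big(\sup_{|y|\le r}\|u_0(\cdot+y)-u_0\|_{L^1}+\frac{\e+\e'}{r^2}\|u_0\|_{L^1}\Big).
$$
So $u^\e$ converges in $C([0,T];L^1)$. The weighted bound, the semigroup property and \eqref{kato} pass to the limit. For the last one, note that its integrand is $f(\max\{u,v\})-f(v)$.
\end{proof}

\begin{remark}
The same computation with $\e'=0$ shows that a weak solution $v\in C([0,T];L^1)$ of \eqref{rd}, with values in $[0,1]$, datum $u_0$ and $\nabla v\in L^1\cap L^2$, coincides with $S_tu_0$. In particular, when $\sigma_s<\sigma_r$ an invading compactly supported datum has no global continuous solution in this class.
\end{remark}

\begin{thebibliography}{99}

\bibitem{AHR} J. An, C. Henderson, L. Ryzhik, \emph{Quantitative steepness, semi-FKPP reactions, and pushmi-pullyu fronts}, arXiv:2208.02880.

\bibitem{ACM} F. Andreu, V. Caselles, J. M. Maz\'on, \emph{A Fisher--Kolmogorov equation with finite speed of propagation}, J. Differential Equations 248 (2010).

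\bibitem{AC} M. Arias, J. Campos, \emph{Traveling waves for a Fisher-type reaction-diffusion equation with a flux in divergence form}, arXiv:2207.06125.

\bibitem{AW} D. G. Aronson, H. F. Weinberger, \emph{Multidimensional nonlinear diffusion arising in population genetics}, Adv. Math. 30 (1978).

\bibitem{AS} M. Avery, A. Scheel, \emph{Universal selection of pulled fronts}, Commun. Amer. Math. Soc. 2 (2022).

\bibitem{BGT} N. H. Bingham, C. M. Goldie, J. L. Teugels, \emph{Regular Variation}, Cambridge University Press, 1987.

\bibitem{B} M. Bramson, \emph{Convergence of solutions of the Kolmogorov equation to travelling waves}, Mem. Amer. Math. Soc. 44 (1983).

\bibitem{CCCSS} J. Calvo, J. Campos, V. Caselles, O. S\'anchez, J. Soler, \emph{Pattern formation in a flux limited reaction-diffusion equation of porous media type}, Invent. Math. 206 (2016).

\bibitem{CCO} J. Calvo, J. Campos, R. Oliver-Bonafoux, \emph{Long-time invasion for flux-saturated reaction-diffusion equations of FKPP type}, arXiv:2612.26801.

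\bibitem{Ca} J. Carrillo, \emph{Entropy solutions for nonlinear degenerate problems}, Arch. Ration. Mech. Anal. 147 (1999).

\bibitem{DGQ} Y. Du, A. G\'arriz, F. Quir\'os, \emph{Travelling-wave behaviour in doubly nonlinear reaction-diffusion equations}, arXiv:2009.12959.

\bibitem{DQZ} Y. Du, F. Quir\'os, M. Zhou, \emph{Logarithmic corrections in Fisher--KPP type porous medium equations}, J. Math. Pures Appl. 136 (2020).

\bibitem{FM} P. C. Fife, J. B. McLeod, \emph{The approach of solutions of nonlinear diffusion equations to travelling front solutions}, Arch. Ration. Mech. Anal. 65 (1977).

\bibitem{F} R. A. Fisher, \emph{The wave of advance of advantageous genes}, Ann. Eugenics 7 (1937).

\bibitem{Ga} J. G\"artner, \emph{Location of wave fronts for the multidimensional KPP equation and Brownian first exit densities}, Math. Nachr. 105 (1982).

\bibitem{Gi} T. Giletti, \emph{Monostable pulled fronts and logarithmic drifts}, NoDEA 29 (2022).

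\bibitem{J} C. K. R. T. Jones, \emph{Asymptotic behaviour of a reaction-diffusion equation in higher space dimensions}, Rocky Mountain J. Math. 13 (1983).

\bibitem{KPP} A. Kolmogorov, I. Petrovsky, N. Piskunov, \emph{\'Etude de l'\'equation de la diffusion avec croissance de la quantit\'e de mati\`ere et son application \`a un probl\`eme biologique}, Bull. Univ. \'Etat Moscou A 1 (1937).

\bibitem{Ku} N. N. Kuznetsov, \emph{Accuracy of some approximate methods for computing the weak solutions of a first-order quasi-linear equation}, USSR Comput. Math. Math. Phys. 16 (1976).

\bibitem{LSU} O. A. Ladyzhenskaya, V. A. Solonnikov, N. N. Ural'tseva, \emph{Linear and Quasilinear Equations of Parabolic Type}, Amer. Math. Soc., 1968.

\bibitem{Ma} H. Matano, \emph{Nonincrease of the lap-number of a solution for a one-dimensional semilinear parabolic equation}, J. Fac. Sci. Univ. Tokyo 29 (1982).

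\bibitem{St} \emph{Reaction-diffusion equations with a Stefan boundary condition: Sharp spreading asymptotics and eventual strict convexity}, preprint, arXiv:2612.46427.

\bibitem{RRR} J.-M. Roquejoffre, L. Rossi, V. Roussier-Michon, \emph{Sharp large time behaviour in $N$-dimensional Fisher--KPP equations}, Discrete Contin. Dyn. Syst. 39 (2019).

\bibitem{R} L. Rossi, \emph{Symmetrization and anti-symmetrization in parabolic equations}, Proc. Amer. Math. Soc. 145 (2017).

\bibitem{Ro} F. Rothe, \emph{Convergence to pushed fronts}, Rocky Mountain J. Math. 11 (1981).

\bibitem{U} K. Uchiyama, \emph{Asymptotic behavior of solutions of reaction-diffusion equations with varying drift coefficients}, Arch. Ration. Mech. Anal. 90 (1985).

\bibitem{W} Y. Wang, \emph{Small perturbation solutions for parabolic equations}, Indiana Univ. Math. J. 62 (2013), arXiv:1111.5888.

\end{thebibliography}

\end{document}
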